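\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\df}{def}
\newcommand{\head}[1]{\bigskip\bigskip\noindent{\bf #1}\par\nobreak\medskip}
\newcommand{\stm}[2]{\medskip\noindent{\bf #1} {\it #2}\par\medskip}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill$\square$\par\medskip}

\begin{document}
\begin{center}
{\bf Curves of genus {\boldmath$g$} on a Hodge generic abelian variety}\\[1cm]
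\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\small {\bf Abstract.} Let $A$ be any complex abelian variety of dimension $n$
whose Hodge group is the full symplectic group. We show that the maps from curves
of genus $g$ to $A$ are spanned by those of bounded degree and those which deform
with $A$ to the general abelian variety. In particular, for $n\geq4$ and
$g\leq n(n-1)/2$, the curves of genus $g$ in all cohomology classes of $A$ together
are generated by finitely many families. Over a number field the bound is
polynomial in the degree of the field and the height of $A$.}

\head{1. Introduction.}

Let $A$ be a complex abelian variety of dimension $n$. The curves of geometric genus
$g$ in a fixed cohomology class of $A$ form a bounded family. For $g=n$, Lange and
Sernesi [LS] identified their translation classes with certain maximal isotropic
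subgroups, and counted them for $n=2,3$. Higher genus in these dimensions is treated
in [BOPY]. For $n\geq4$ a curve of small genus is an accident, and the description
in [LS] does not tell how often the accident occurs. The problem is to describe the
curves of genus $g$ in all classes at once.

There are two evident ways to obtain curves of genus $g$ and of arbitrarily large
degree. One can take integral linear combinations of maps from one curve to $A$. And
if the general abelian variety contains a curve of genus $g$, one can transport such
curves to $A$ from the abelian varieties isogenous to $A$, as happens in [LS]. We
prove that for a Hodge generic $A$ there is no third way (Theorem 2.1). The theorem
holds for {\it every} such $A$, including those defined over number fields, which are
the hardest case. It follows from a general theorem on abelian schemes (Theorem 2.2),
a statement of Zilber--Pink type.

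For $g=n$ the question concerns the Jacobians in one isogeny class. It is then a case
of the Andr\'e--Pink--Zannier conjecture, for which see Orr [Or] and Richard and
Yafaev [RY]. Their hybrid conjecture also allows a complementary factor with complex
multiplication (see [R]). For $g>n$ the Jacobian is isogenous to $A\times B$ with
$B$ arbitrary, and neither the height nor the field of definition of $B$ is under
control. Extending work of Masser and Zannier [MZ], Tsimerman [T] showed that most
$A$ over $\Qb$ of dimension $n\geq4$ contain no curve of genus $g$, provided that
the very general one contains none and $g<2n$. For $g\geq2n$ his lower bound for
Galois orbits is obstructed by possible congruences $A[p]\simeq B[p]$, even for a
single $A$. A free complementary factor also occurs in [OA], for one-parameter
families of abelian surfaces with a CM factor.

We get around the congruences by bounding the height of the Jacobian, using the
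positivity of the Hodge bundle (Section 3). The passage from a nondegenerate
semipositive form to a height inequality is modelled on [DGH]. The rest of the
argument follows the strategy of Pila and Zannier as used in [HP], [DR], [MZ] and [T]
(Sections 4 and 5). In Section 6 we return to counting. We do not compute the
constants, and we do not determine the least genus of a curve on the very general
abelian variety.

\head{2. Statements of the results.}

We begin with some definitions. The genus of an irreducible curve is that of its
normalization. The qualitative assertions below are invariant under isogeny, so we
assume that $A$ carries a principal polarization $\theta$. We call $A$ {\it Hodge
generic} if its Hodge group is $\Sp(H_1(A,\Q))$. This implies $\End(A)=\Z$. For odd
$n$ the two conditions are equivalent [Ri].

Let $A$ be Hodge generic, $B$ principally polarized, and $\varphi:A\to B$ a
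homomorphism with dual $\hat\varphi:B\to A$. Then
$$
\hat\varphi\varphi=d(\varphi)\cdot1_A,
$$
and $d$ is a positive definite integral quadratic form on $\Hom(A,B)$. For a smooth
projective curve $C$ let $\Mor(C,A)$ be the group of morphisms $C\to A$ modulo
translations. The map $f\mapsto f^*$ identifies it with $\Hom(A,J(C))$. We write
$d(f)=d(f^*)$. As in [LS], Lemma 3.1, we have
$$
f_*[C]=d(f)\,\frac{\theta^{n-1}}{(n-1)!}.
$$

Let $\cA_n$ be the moduli space of principally polarized abelian varieties of
dimension $n$ with symplectic level 3 structure. Let $\cB\to S$ be a principally
polarized abelian scheme over a variety $S$. The triples $(A',s,\varphi)$ with
$A'\in\cA_n$, $s\in S$ and $\varphi\in\Hom(A',\cB_s)$ form a scheme $\bH_S$,
unramified over $\cA_n\times S$. The part on which $\tr(\hat\varphi\varphi)$ is
below a given bound is finite over $\cA_n\times S$. We call $\varphi:A\to\cB_s$
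\begin{itemize}
\item[(i)] {\it persistent}, if $(A,s,\varphi)$ lies on an irreducible component of
$\bH_S$ which dominates $\cA_n$;
\item[(ii)] {\it isolated}, if $(A,s,\varphi)$ is an isolated point of the fibre of
$\bH_S$ over $A$.
\end{itemize}
Both notions are invariant under the automorphisms of $\C$ fixing a field of
definition of $\cB\to S$. For maps $f:C\to A$ they refer to the universal Jacobian
over the moduli space of curves with level 3 structure. Thus $f$ is persistent if
$(C,f)$ deforms along with $A$ to a general abelian variety.

For an abelian variety $B$ over $\Qb$ let $h(B)$ be the maximum of 1 and the stable
Faltings height. If $(A,\theta)$ is defined over a number field $K$, put
$\Delta(A)=[K:\Q]\,h(A)$.

\stm{Theorem 2.1.}{Let $A$ be a Hodge generic complex abelian variety and $g\geq2$.
There is a number $b$ such that, for every smooth projective curve $C$ of genus $g$,
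the space $\Mor(C,A)\otimes\Q$ is spanned by the persistent maps and the maps with
$d(f)\leq b$.

If $A$ is defined over a number field, one can take $b=c\,\Delta(A)^\kappa$ with $c$
and $\kappa$ depending only on $g$.}

This is a special case of the following theorem.

\stm{Theorem 2.2.}{Let $\cB\to S$ be a principally polarized abelian scheme of
relative dimension $g$ over a variety over $\Qb$, and $A$ a Hodge generic complex
abelian variety. There is a number $b$ such that, for every $s\in S(\C)$, the space
$\Hom(A,\cB_s)\otimes\Q$ is spanned by the persistent homomorphisms and the
homomorphisms with $d(\varphi)\leq b$.

If $A$ is defined over a number field, one can take $b=c\,\Delta(A)^\kappa$, where
$c$ depends only on $\cB\to S$ and $\kappa$ only on $g$.}

Let $\gamma(n)$ be the least genus of a curve on a very general principally
polarized abelian variety of dimension $n$. Pirola [P2] proved that
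$\gamma(n)>n(n-1)/2$ for $n\geq4$. Let $\cM_g(A)\subset\cM_g$ be the set of curves
admitting a nonconstant map to $A$. A priori it is a countable union of subvarieties.

\stm{Corollary 2.3.}{Let $A$ be Hodge generic of dimension $n$ and
$2\leq g<\gamma(n)$. Then $\cM_g(A)$ is Zariski closed. There are finitely many
algebraic families of tuples $(C,f_1,\ldots,f_r)$, with $C$ of genus $g$ and
$f_i\in\Mor(C,A)$, such that every curve of genus $g$ in $A$ is a translate of
$$
(m_1f_1+\cdots+m_rf_r)(C)
$$
for one of these tuples and some integers $m_i$.}

\pf Since $g<\gamma(n)$, no nonconstant map is persistent. So the lattice
$\Mor(C,A)$, of rank $r\leq g/n$, contains $r$ independent vectors with $d\leq b$.
It therefore has a basis with $d\leq r^2b$. The tuples $(C,f_1,\ldots,f_r)$ with
$0<d(f_i)\leq r^2b$ form a scheme which is finite over the moduli space of curves
with level structure. Both assertions follow. \eop

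Thus, if $\cM_g(A)$ has infinitely many components for a single Hodge generic $A$,
then the very general abelian variety of dimension $n$ contains a curve of genus at
most $g$. By specialization so does every abelian variety of that dimension. We shall
see in Section 6 that the persistent maps cannot be omitted from Theorem 2.1.

In what follows $c$ denotes positive constants depending only on the family under
consideration, unless we say otherwise. Its value may change from line to line.

\head{3. Heights of isolated homomorphisms.}

\stm{Proposition 3.1.}{Let $\cB\to S$ be as in Theorem 2.2. For every Hodge generic
$A$ over $\Qb$, every $s\in S(\Qb)$ and every nonzero isolated $\varphi:A\to\cB_s$,
$$
h(\cB_s)\leq c\,\bigl(h(A)+\log d(\varphi)\bigr).
$$}

We may fix $n=\dim A\leq g$. Let $E$ be the Hodge bundle of invariant 1-forms on
$\cB/S$. Let $\mathbf G\to S$ be the Grassmann bundle of its quotients of rank $n$,
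with tautological sequence
$$
0\longrightarrow N\longrightarrow E\longrightarrow Q\longrightarrow0.
$$
The polarization defines the Hodge metric on $E$, and $Q$ gets the quotient metric.
Let $\omega$ be the curvature form of $\det Q$. A nonzero $\varphi:A\to\cB_s$ has
finite kernel, so $\varphi^*:E_s\to H^0(A,\Omega^1)$ is surjective and defines a
point $y_\varphi\in\mathbf G$.

\stm{Lemma 3.2.}{The form $\omega$ is semipositive. Let $Y\subset\mathbf G$ be an
irreducible closed subvariety of positive dimension which contains $y_\varphi$ for
some isolated $\varphi$. Then $\omega|_Y$ is positive definite at some smooth point
of $Y$.}

\pf Trivialize the local system $H^1(\cB_s,\C)$ locally, with fibre $H$. Then
$H=E\oplus\overline E$ is an orthogonal decomposition for a flat hermitian form. Let
$V\subset E$ be the orthogonal complement of $N$. We regard $y\mapsto V_y$ as a real
analytic map to the Grassmannian $\mathrm{Gr}(n,H)$. A point $y$ is determined by
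$V_y$ and its image $s\in S$.

For a tangent vector $\xi$ of type $(1,0)$ let $\alpha_\xi:E\to H/E$ and
$\beta_\xi:N\to Q$ be the second fundamental forms. Griffiths' formulas for the
curvature of the Hodge bundle [G] and of a quotient bundle give, up to a positive
factor,
$$
\omega(\xi,\bar\xi)=\|\alpha_\xi|_V\|^2+\|\beta_\xi\|^2. \eqno(1)
$$
Let $v$ be a smooth section of $V$. Since $E$ and $N$ are holomorphic subbundles,
$\partial_\xi v$ has no component in $N$, and its component in $\overline E$ is
$\alpha_\xi v$. Likewise $\partial_{\bar\xi}v$ has no component in $\overline E$, and
its component in $N$ is $-\beta_\xi^*v$. So if (1) vanishes, the differential of the
map $V$ kills $\xi$ and $\bar\xi$.

Suppose that $\omega|_Y$ is degenerate at every smooth point. The rank of the
differential of $V$ is locally constant on a dense open subset of $Y$. Through each
point $y$ of this subset there passes a real arc on which $V$ is constant. Hence the
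complex analytic set
$$
T(V_y)=\{s'\in S: V_y\subset E_{s'}\}
$$
has positive dimension at the image of $y$. The sets $T(V)$ are the fibres of the
holomorphic map $\{(s',V):V\subset E_{s'}\}\to\mathrm{Gr}(n,H)$. By upper
semicontinuity of the fibre dimension, the same conclusion holds for {\it every}
$y\in Y$.

For $y=y_\varphi$ we have $V_y=\hat\varphi^*H^0(A,\Omega^1)$. So $T(V_y)$ is the
locus on which $\hat\varphi$, and hence $\varphi$, remains a homomorphism. This
contradicts the assumption that $\varphi$ is isolated. \eop

\noindent{\bf Proof of Proposition 3.1.} Let $y\in\mathbf G(\Qb)$ lie over $s$.
Choose a number field over which $y$ is defined and $\cB_s$ is semistable. The
N\'eron lattice and the Hodge metrics give $E_s$ a norm at each place. Let $h_Q(y)$
be the normalized Arakelov degree of $\det Q_y$ for the quotient norms.

For $y=y_\varphi$ the isomorphism $Q_y\to H^0(A,\Omega^1)$ has norm at most 1 at the
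finite places, by the N\'eron property. Its norm is $\sqrt{d(\varphi)}$ at the
infinite places. As $A$ is principally polarized, the determinant of its Hodge
metric is the Faltings metric up to a constant. Therefore
$$
h_Q(y_\varphi)\leq h(A)+\frac n2\log d(\varphi)+c. \eqno(2)
$$
By noetherian induction on $\mathbf G$ it now suffices to prove the following. If $Y$
is as in Lemma 3.2 and defined over $\Qb$, then
$$
h(\cB_s)\leq c\max(1,h_Q(y)) \eqno(3)
$$
for the algebraic points $y$ of a Zariski dense open subset of $Y$.

We may replace $Y$ by a finite cover of a dense open subset. By [FC], Chapters IV and
V, and resolution of singularities, we may then assume the following. There is a flat
projective scheme $\mathcal Y$ over a ring of integers, with smooth generic fibre
$\overline Y$, such that $Y$ is the complement of a normal crossing divisor
$\partial\subset\overline Y$. The pullback of $\cB$ extends to a semiabelian scheme
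over $\mathcal Y$, and $Q$ extends to a locally free quotient of its Hodge bundle.
(For the last point, pass to the closure in the Grassmann bundle before resolving.)

At the finite places these models define exactly the norms used above. At the
infinite places the Hodge metric has logarithmic singularities. This means that its
ratio to a smooth metric lies between $\lambda^{-c}$ and $\lambda^c$, where
$\lambda\geq2$ is a local height function of $\partial$. The same then holds for the
metrics on $\det E$ and $\det Q$.

The local weights of the metric on $\det Q$ are plurisubharmonic off $\partial$ and
are $O(\log\lambda)$. So they extend to plurisubharmonic functions across
$\partial$. The volume of a line bundle is at least the integral of the top power of
the absolutely continuous part of any closed positive current in its class ([Bo],
Theorem 1.2). Thus Lemma 3.2 gives
$$
\mathrm{vol}(\overline Y,\det Q)\geq\int_Y\omega^{\dim Y}>0,
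$$
and $\det Q$ is big. Let $h_0\geq2$ be an ample Weil height on $\overline Y$. By
Kodaira's lemma a Weil height of $\det Q$ is at least $c^{-1}h_0-c$ outside a proper
closed subset.

The mean of $\lambda$ over the conjugates of $y$ is at most $c\,h_0(y)$. By concavity
of the logarithm, $h_Q$ differs from a Weil height of $\det Q$ by at most
$c\log h_0$. Hence $h_0\leq c\max(1,h_Q)$ on a dense open subset. The same comparison
for $\det E$ gives $h(\cB_s)\leq c\,h_0(y)$. This proves (3). \eop

\head{4. Unlikely intersections.}

We regard the Siegel space $\fH_g$ as an open subset of the Grassmannian $\Lambda_g$
of Lagrangian subspaces of $\C^{2g}$. A point $x$ corresponds to the kernel $F_x$ of
the map from the complex homology to the Lie algebra. An integral $2g\times2n$ matrix
$\varphi$ defines a homomorphism between the abelian varieties of $\tau\in\fH_n$ and
$x\in\fH_g$ if and only if $\varphi F_\tau\subset F_x$.

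Let $X\subset\prod\cA_{g_i}$ be smooth, irreducible and locally closed. Let $\wt X$
be a connected component of its preimage in
$\prod\fH_{g_i}\subset\Lambda=\prod\Lambda_{g_i}$. Let $G_X$ be the identity
component of the Zariski closure of its monodromy group. We use the following two
known results.
\begin{itemize}
\item[(M)] ([An], [Mo]) The group $G_X$ is normal in the derived group of the generic
Hodge group of $X$. It acts trivially on the $i$-th factor only if $X\to\cA_{g_i}$ is
constant. The manifold $\wt X$ lies in a single closed orbit $D_X\subset\Lambda$ of
$G_X(\C)$. This is the compact dual of the smallest weakly special domain containing
$\wt X$.
\end{itemize}
Put $\df(X)=\dim D_X-\dim X$. For an irreducible complex analytic germ
$U\subset\prod\fH_{g_i}$ put $\df(U)=\dim\overline U-\dim U$, where $\overline U$ is
the Zariski closure in $\Lambda$.
\begin{itemize}
\item[(AS)] (Ax--Schanuel, [MPT]) If $X$ is a smooth dense open subset of the Zariski
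closure of the image of $U$, then $\df(U)\geq\df(X)$.
\end{itemize}

The first lemma explains the role of Hodge genericity. The weight argument in its
proof is taken from [De], 1.3. Compare also [T], Section 4.

\stm{Lemma 4.1.}{Let $\cB$ be a nonisotrivial polarized abelian scheme over a smooth
irreducible variety, with simple geometric generic fibre and connected monodromy
group $G$. Let $\varphi:A\to\cB_s$ be nonzero, with $A$ Hodge generic. Then $G$ is
almost simple over $\Q$, and there is a homomorphism $\iota:\Sp_{2n}\to G$ with
$\iota(p)\varphi=\varphi p$.}

\pf The generic Hodge group $M$ acts irreducibly on $H=H_1(\cB_s,\Q)$ and contains
the Hodge group $M_s$ of $\cB_s$. Restriction to the image of $\varphi$ is a
surjection $M_s\to\Sp_{2n}$. It has a section $\iota$, because $M_s$ is reductive and
$\Sp_{2n}$ is simply connected.

Let $M_1,\ldots,M_r$ be the almost $\Q$-simple factors of $M^{\rm der}$. We may
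assume that $\iota$ projects nontrivially to $M_1^{\rm ad}$. Then $M_1$ is isotropic
over $\Q$, so $M_1(\R)$ has no compact factor. Hence the Hodge cocharacter $\mu$
projects nontrivially to every simple factor of $M^{\rm ad}_{1,\C}$.

Suppose $r\geq2$. By minimality of the Hodge group, $\mu$ projects nontrivially to
some simple factor of $M^{\rm ad}_{2,\C}$. Choose an irreducible summand $H'$ of
$H_\C$ on which the corresponding factor of $M_{2,\C}$ acts nontrivially. Since $H$
is irreducible, $H^{M_1}=0$. So some simple factor of $M_{1,\C}$ also acts
nontrivially on $H'$. Now $H'$ is a tensor product of representations of the simple
factors and the centre, and $\mu$ has at least two weights on each of two of them.
So it has at least three weights on $H'$. But it has only two weights on $H_\C$.

Thus $M^{\rm der}$ is almost simple. By (M) it equals $G$, and it contains the image
of $\iota$. \eop

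The next two statements are forms of the geometric Zilber--Pink theorem of [DR] and
[BKU]. We prove the versions which we need.

\stm{Lemma 4.2.}{Let $X$ be defined over an algebraically closed field $k\subset\C$.
Suppose that $G_X=\prod G_i$ with $G_i\subset\Sp_{2g_i}$ nontrivial and almost simple
over $\Q$. Fix an integer $a$. Consider the points $x\in\wt X$ lying on a closed set
$W\subset\Lambda$, defined by equations of degree at most $a$, such that the germ $U$
of $\wt X\cap W$ at $x$ satisfies
\begin{itemize}
\item[\rm(i)] $\dim U>0$ and $\dim_xW-\dim U<\df(X)$;
\item[\rm(ii)] $x$ is isolated in its fibre under each projection $U\to\fH_{g_i}$.
\end{itemize}
Their images lie in a proper closed subset of $X$ defined over $k$.}

\pf Let $P\to X$ be the bundle of symplectic frames of the de Rham homology of the
factors. The Gauss--Manin connection defines an algebraic foliation of $P$, and the
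Hodge filtration defines a morphism $\pi:P\to\Lambda$. Both are defined over $k$. On
each leaf, $\pi$ is the period map followed by a linear automorphism of $\Lambda$.
The sets $W$ form an algebraic family $(W_t)$ defined over $\Q$.

Let $U_{p,t}$ be the germ at $p$ of the intersection of $\pi^{-1}(W_t)$ with the leaf
through $p$, and $(\mathcal O,\mathfrak m)$ its local ring. We have
$\dim U_{p,t}\geq m$ if and only if
$\dim_\C\mathcal O/\mathfrak m^\nu\geq\binom{\nu+m-1}{m}$ for all $\nu\geq1$. Each of
these inequalities bounds the rank of a matrix whose entries are derivatives, along
the foliation, of the equations of $\pi^{-1}(W_t)$. So the condition
$\dim U_{p,t}\geq m$ is Zariski closed and defined over $k$. The same applies to the
fibres in (ii). Hence the pairs $(p,t)$ satisfying (i) and (ii) form a constructible
set over $k$.

If its image in $X$ is dense, then it contains a point whose Hodge group is the
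generic one. Take $x$, $W$ and $U$ at such a point. Let $U_0$ be a component of $U$
of maximal dimension, and $X'$ the smooth locus of the Zariski closure of its image
in $X$. Then $X'$ and $X$ have the same generic Hodge group. So $G_{X'}$ is normal in
$G_X$ by (M). By (ii) and (M) it projects nontrivially to each $G_i$. Therefore
$G_{X'}=G_X$, and (AS) gives
$$
\dim_xW-\dim U\geq\df(U_0)\geq\df(X')\geq\df(X).
$$
This contradicts (i). \eop

For the rest of this section let $S\subset\cA_g$ be a smooth irreducible locally
closed subvariety over $k$, satisfying the following condition.
\begin{itemize}
\item[$(*)$] $\dim S>0$, the geometric generic fibre of the universal family
$\cB\to S$ is simple, and some fibre has a Hodge generic isogeny factor.
\end{itemize}
Write $G=G_S$ and $D=D_S$. By Lemma 4.1 the group $G$ is almost simple over $\Q$.

\stm{Proposition 4.3.}{There is a dense open subset $S^\circ\subset S$, defined over
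$k$, which does not meet the image of any irreducible germ $U\subset\wt S$ with
$\dim U>0$ and $\df(U)<\df(S)$.}

\pf Let $X'$ be the smooth locus of the Zariski closure in $S$ of the image of $U$.
By (AS) we have $\df(X')<\df(S)$. The connected semisimple subgroups of
$\mathrm{GL}_{2g}(\C)$ form finitely many conjugacy classes. So their closed orbits
in the Grassmannian, and in particular $D_{X'}$, are defined by equations of bounded
degree. Since $\wt X'\subset\wt S\cap D_{X'}$, every point of $\wt X'$ satisfies
condition (i) of Lemma 4.2 for $X=S$ and $W=D_{X'}$. Condition (ii) is automatic, as
there is only one factor. So $X'$ lies in a proper closed subset of $S$ which is
defined over $k$ and independent of $U$. \eop

For $\tau\in\fH_n$ and a complex $2g\times2n$ matrix $\varphi$ put
$$
D_{\varphi,\tau}=\{F\in D:\varphi F_\tau\subset F\}.
$$

\stm{Lemma 4.4.}{Let $A$ be Hodge generic with period point $\tau$, and let
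$x\in\wt S$ lie over $s\in S^\circ$. If $\varphi:A\to\cB_s$ is not persistent, then
it is isolated, and
$$
x\in D_{\varphi,\tau},\qquad\dim_xD_{\varphi,\tau}<\df(S). \eqno(4)
$$}

\pf Note that $\varphi\neq0$. Let $U$ be the germ of $\wt S\cap D_{\varphi,\tau}$ at
$x$. Let $D_0$ be a component of the germ of $D_{\varphi,\tau}$ at $x$, of maximal
dimension $m$. Suppose that $\dim U\leq m-\df(S)$. The germ
$$
I=\{(u,F)\in G(\C)\times D_0: uF\in\wt S\}
$$
at $(1,x)$ is cut out by $\df(S)$ equations. So its components have dimension at
least $\dim G+m-\df(S)$. The fibre of $I\to G(\C)$ over 1 has dimension at most
$m-\df(S)$. By Remmert's theorem the map $I\to G(\C)$ is open at $(1,x)$.

Take $u=\iota(p)$ with $p\in\Sp_{2n}(\R)$ close to 1 and $\iota$ as in Lemma 4.1. We
obtain a point $uF\in\wt S$ close to $x$ with
$$
\varphi(pF_\tau)=u\varphi F_\tau\subset uF.
$$
The points $p\tau$ fill a neighbourhood of $\tau$. So every neighbourhood of
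$(A,s,\varphi)$ in $\bH_S$ maps onto a neighbourhood of $A$. Then $\varphi$ is
persistent, contrary to the assumption.

Hence $m-\dim U<\df(S)$. If $\dim U$ were positive, a component of $U$ of maximal
dimension would contradict Proposition 4.3. So $\dim U=0$, which gives both
assertions. \eop

On Siegel's fundamental domain and its translates, the map $\fH_g\to\cA_g$ is
definable in the o-minimal structure $\R_{\rm an,exp}$ [PS]. Finitely many translates
cover $\cA_g$, and the preimage of $S^\circ$ in their union has finitely many
connected components. Move each of them into $\wt S$ by an element of the level 3
congruence group. We obtain a definable set $\Omega\subset\wt S$ with image
$S^\circ$, contained in finitely many translates of the fundamental domain.

\stm{Lemma 4.5.}{For every $\varepsilon>0$ there is a constant $c_\varepsilon$ with
the following property. For all $\tau\in\fH_n$ and $T\geq1$, at most
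$c_\varepsilon T^\varepsilon$ points $x\in\Omega$ satisfy {\rm(4)} for some integral
matrix $\varphi$ with entries of absolute value at most $T$.}

\pf Let $\mathcal X_\tau$ be the set of pairs $(\varphi,x)$ satisfying (4), with
$\varphi$ real and $x\in\Omega$. These sets form a definable family. We use the
Pila--Wilkie theorem in the form of [HP], Corollary 7.2. It provides a
$c_\varepsilon$ such that, if the bound fails, there is a continuous path
$(\varphi(t),x(t))$ in $\mathcal X_\tau$ with $\varphi(t)$ semialgebraic and $x(t)$
nonconstant.

The path $\varphi(t)$ lies in a complex algebraic set $\Phi$ of dimension at most 1.
Choose $t_0$ such that $x(t)$ is not constant near $t_0$. By (4) the algebraic set
$$
\{(\varphi,F)\in\Phi\times D:\varphi F_\tau\subset F\}
$$
has dimension at most $\df(S)$ at $(\varphi(t_0),x(t_0))$. Let $W\subset D$ be the
closure of the projection of its components through this point. Then
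$\dim W\leq\df(S)$, and $x(t_0)$ is not isolated in $\wt S\cap W$. So there is an
irreducible germ $U\subset\wt S\cap W$ at $x(t_0)$ with $\dim U>0$ and
$\df(U)\leq\df(S)-1$. This contradicts Proposition 4.3. \eop

\head{5. Proof of the theorem.}

We need two known estimates. Let $B$ be a principally polarized abelian variety over
a number field. The constants $c$ and $\kappa_0$ in these estimates depend only on
$\dim B$.
\begin{itemize}
\item[(E)] ([MW], see also [MZ]) The space $\End(B_\C)\otimes\Q$ is spanned by
endomorphisms $u$ with $\tr(\hat uu)\leq c\,\Delta(B)^{\kappa_0}$.
\item[(P)] (Masser's matrix lemma, see [Au]) For every complex embedding, the period
matrix of $B$ in Siegel's fundamental domain has entries of absolute value at most
$c\,\Delta(B)$.
\end{itemize}

\stm{Proposition 5.1.}{Let $S\subset\cA_g$ be defined over $\Qb$ and satisfy $(*)$.
Let $A$ be Hodge generic and defined over a number field, and let $s\in S^\circ(\C)$.
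Then $\Hom(A,\cB_s)\otimes\Q$ is spanned either by persistent homomorphisms or by
homomorphisms with $d(\varphi)\leq c\,\Delta(A)^\kappa$, where $\kappa$ depends only
on $g$.}

\pf Put $\Delta=\Delta(A)$. Enlarging the field $K$ of $A$ by an extension of bounded
degree, we may assume that $S$, $S^\circ$ and a level structure on $A$ are defined
over $K$. Suppose that the first alternative fails. Let $d$ be the least integer such
that the homomorphisms with $d(\varphi)\leq d$ span $\Hom(A,\cB_s)\otimes\Q$. One of
them, say $\varphi$, is not persistent.

By Lemma 4.4 it is isolated. Since the fibre of $\bH_S$ over $A$ is defined over $K$,
the point $s$ is algebraic. Put $\delta=[K(s):K]$. Proposition 3.1 gives
$h(\cB_s)\leq c(\Delta+\log d)$. Now (E), applied to $A\times\cB_s$, gives
$d\leq c\,(\delta\Delta(\Delta+\log d))^{\kappa_0}$. It follows that
$$
d\leq c\,(\delta\Delta)^{\kappa_1},\qquad
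\Delta(\cB_s)\leq c\,(\delta\Delta)^{\kappa_1}, \eqno(5)
$$
with $\kappa_1\geq1$ depending only on $g$.

Let $\tau$ be the period point of $A$ in the fundamental domain. Each of the $\delta$
conjugates $s^\sigma$ of $s$ over $K$ lies in $S^\circ$, so it has a preimage
$x_\sigma\in\Omega$. The conjugate homomorphism $\varphi^\sigma:A\to\cB_{s^\sigma}$
is not persistent. By Lemma 4.4 its matrix satisfies (4) at $x_\sigma$.

This matrix multiplies Hodge norms by $\sqrt{d(\varphi)}$. By (P), the Hodge norms at
$\tau$ and $x_\sigma$ differ from the euclidean norms by factors of at most
$c\,\Delta^{1/2}$ and $c\,\Delta(\cB_s)^{1/2}$. So by (5) the entries of the matrix
are bounded by $T=c\,(\delta\Delta)^{2\kappa_1}$. Lemma 4.5 with
$\varepsilon=1/(4\kappa_1)$ gives $\delta\leq c\,(\delta\Delta)^{1/2}$, that is,
$\delta\leq c\,\Delta$. By (5) we get $d\leq c\,\Delta^{2\kappa_1}$. \eop

If $A$ is not defined over $\Qb$, one can spread it out and argue geometrically. This
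is a familiar device for unlikely intersections, see [BD].

\stm{Proposition 5.2.}{Let $A$ be Hodge generic and not definable over $\Qb$. Let
$k\subset\C$ be the algebraic closure of its field of moduli. Let $S\subset\cA_g$ be
defined over $k$ and satisfy $(*)$. Then for all $s$ in a dense open subset of $S$
defined over $k$, every homomorphism $A\to\cB_s$ is persistent.}

\pf Let $Z\subset\cA_n$ be the smallest closed subvariety over $\Qb$ containing $A$,
and $e=\dim Z>0$. Let $X$ be the smooth locus of the smallest closed subvariety of
$\cA_n\times\cA_g$ over $\Qb$ containing $\{A\}\times S$. Then $\dim X=e+\dim S$.
After shrinking $S$ we may assume that $S=S^\circ$ and that $\{A\}\times S$ is open
in the fibre of $X\to Z$ over $A$.

As $A$ is a generic point of $Z$ over $\Qb$, this is a general fibre. Therefore
$1\times G$ is normal in $G_X$. The image of $G_X$ in $\Sp_{2g}$ is almost simple by
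Lemma 4.1, so it equals $G$. The image of $G_X$ in $\Sp_{2n}$ is the whole group by
(M), because $e>0$ and $Z$ contains the Hodge generic point $A$. Thus
$$
G_X=\Sp_{2n}\times G,\qquad\df(X)=\dim\Lambda_n-e+\df(S).
$$

Suppose that $\varphi:A\to\cB_s$ is not persistent, and let $(\tau,x)\in\wt X$ lie
over $(A,s)$. The set
$$
W=\{(F',F)\in\Lambda_n\times D:\varphi F'\subset F\}
$$
is defined by equations whose degree is bounded independently of $\varphi$. By (4)
its dimension at $(\tau,x)$ is less than $\dim\Lambda_n+\df(S)$.

The germ $U$ of $\wt X\cap W$ at $(\tau,x)$ is the germ at $(A,s,\varphi)$ of the
scheme of homomorphisms over $X$. This scheme is defined over $\Qb$, and $A$ is
generic in $Z$. Hence $\dim U\geq e$, and condition (i) of Lemma 4.2 holds. The fibre
of $U\to\fH_n$ over $\tau$ is a point, since $\varphi$ is isolated by Lemma 4.4. The
map $U\to\fH_g$ is injective, since $F'=\varphi^{-1}(F)$. So condition (ii) holds as
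well.

By Lemma 4.2, all such points $(A,s)$ lie in one proper closed subset of $X$ defined
over $\Qb$. By the definition of $X$, this subset does not contain $\{A\}\times S$.
\eop

\noindent{\bf Proof of Theorem 2.2.} Let $k\subset\C$ be the algebraic closure of the
field of moduli of $A$. We prove the theorem for all families over $k$, by noetherian
induction on $S$. A homomorphism which is persistent for a subvariety of $S$ is
persistent for $S$. So it suffices to prove the assertion on a dense open subset,
defined over $k$, of an irreducible $S$. For the uniform bound when $k=\Qb$, this
subset must be independent of $A$.

After replacing $S$ by a finite \'etale cover of a dense open subset, there is an
isogeny
$$
(u_i):\prod\cB_i\longrightarrow\cB,
$$
where the $\cB_i$ are principally polarized abelian schemes with level 3 structure
and simple geometric generic fibres. After shrinking $S$ again, each moduli map is a
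flat morphism $S\to S_i$ onto a smooth locally closed subvariety
$S_i\subset\cA_{g_i}$.

The space $\Hom(A,\cB_s)\otimes\Q$ is spanned by the $u_i\varphi$ with
$\varphi\in\Hom(A,\cB_{i,s})$. The eigenvalues of $\hat u_iu_i$ are constant on $S$,
so $d(u_i\varphi)\leq c\,d(\varphi)$. If $\varphi$ is persistent for $S_i$, then
$u_i\varphi$ is persistent for $S$, because generizations lift along flat morphisms.
It therefore suffices to treat a dense open subset of each $S_i$.

If $S_i$ is a point, then $\cB_i$ is a fixed abelian variety $B$. In this case
$\Hom(A,B)$ is finitely generated, and for $k=\Qb$ the estimate (E) for $A\times B$
gives the required bound. If no fibre of $\cB_i$ has a Hodge generic factor, there is
nothing to prove. In the remaining case $S_i$ satisfies $(*)$. We then apply
Proposition 5.1 if $k=\Qb$, where $S_i^\circ$ does not depend on $A$, and
Proposition 5.2 otherwise. \eop

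\head{6. The number of curves in all classes.}

Let $N_g(A,d)$ be the number of translation classes of curves of genus $g$ in the
class $d\,\theta^{n-1}/(n-1)!$. For $g=n$ these are the numbers studied in [LS],
where the question of generating functions is raised for $n=3$. For $n\geq4$ the
generating function has a very simple shape.

\stm{Proposition 6.1.}{Let $A$ be Hodge generic of dimension $n\geq4$, and let
$n\leq g<(6n-1)/5$. Then $\cM_g(A)$ consists of finitely many curves
$C_1,\ldots,C_l$. There are positive integers $d_i$ and numbers
$\varepsilon_i\in\{1,2\}$ such that
$$
\sum_{d\geq1}N_g(A,d)\,q^d=\sum_{i=1}^l\varepsilon_i\sum_{m\geq1}q^{d_im^2}.
$$
In particular the numbers $N_g(A,d)$ are bounded. Up to an additive constant, their
generating function is a modular form of weight $1/2$.}

\pf We have $g<\gamma(n)$, so Corollary 2.3 applies. By a theorem of Xiao [X], the
fixed part of the Jacobian of a nonisotrivial family of curves of genus $g$ has
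dimension at most $(5g+1)/6$, which is less than $n$. So the finitely many families
of Corollary 2.3 are isotrivial, and $\cM_g(A)$ is finite.

Since $g<2n$, we have $\Mor(C_i,A)=\Z f_i$. Put $d_i=d(f_i)$, so that
$d(mf_i)=d_im^2$. Every curve in $A$ has genus at least $n$, and $g<2n-1$. By the
Hurwitz formula each $mf_i$ with $m\neq0$ is birational onto its image. Hence the
translation classes of curves with normalization $C_i$ correspond to the orbits of
$\mathrm{Aut}(C_i)$ on $\Z f_i\setminus\{0\}$. This group acts through $\pm1$. We put
$\varepsilon_i=2$ if the action is trivial and $\varepsilon_i=1$ otherwise. \eop

For hyperelliptic curves no restriction on the genus is needed.

\stm{Proposition 6.2.}{Let $A$ be Hodge generic of dimension $n\geq3$. For every $g$,
only finitely many hyperelliptic curves of genus $g$, up to isomorphism, are
normalizations of curves in $A$.}

\pf Pirola [P1] proved that a very general abelian variety of dimension at least 3
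contains no hyperelliptic curve, and that hyperelliptic curves in an abelian variety
are rigid up to translation. A curve of genus at least 2 covered by a hyperelliptic
curve is again hyperelliptic. So no nonzero homomorphism is persistent for the family
of hyperelliptic Jacobians of genus $g$.

Apply Theorem 2.2 to this family. As in Corollary 2.3 we obtain finitely many
irreducible families of tuples $(C,f_1,\ldots,f_r)$. For fixed integers $m_i$ the
image of $\sum m_if_i$ is constant up to translation in each family, and hence so is
the degree of $C$ over it. If this degree is 1, all curves $C$ of the family are
isomorphic. \eop

Finally we show that the persistent maps are needed in Theorem 2.1.

\stm{Proposition 6.3.}{Suppose that the very general principally polarized abelian
variety of dimension $n$ admits a nonconstant map from a curve of genus $g\geq2$. Let
$A$ be Hodge generic of dimension $n$. Then there is no $b$ such that
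$\Mor(C,A)\otimes\Q$ is spanned by maps with $d(f)\leq b$ for all $C$ of genus $g$.}

\pf There is a smooth irreducible variety $T$ dominating $\cA_n$, with a family of
nonzero homomorphisms $\psi_t:A_t\to J(C_t)$. The image of $\psi_t$ has finite
intersection with the maximal isotrivial abelian subscheme $J_0$ of the relative
Jacobian.

The homomorphisms $A\to J(C_t)$ with $d\leq b$ form a scheme which is finite over
$T$. For $t$ in a dense open subset they all lie on components dominating $T$, so
their images lie in $J_{0,t}$. The isogeny class of $A$ is dense in $\cA_n$, so this
open subset contains a point $t$ with an isogeny $u:A\to A_t$. Then $\psi_tu$ is not
in the span of the homomorphisms with $d\leq b$. \eop

\vspace{0.7cm}
\begin{center}
{\bf References:}
\end{center}
\begin{itemize}
\item[{[An]}] Y. Andr\'e: Mumford--Tate groups of mixed Hodge structures and the
theorem of the fixed part, Compositio Math. 82 (1992).
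\item[{[Au]}] P. Autissier: Un lemme matriciel effectif pour les vari\'et\'es
ab\'eliennes principalement polaris\'ees, Bull. London Math. Soc. 45 (2013).
\item[{[BKU]}] G. Baldi, B. Klingler, E. Ullmo: On the distribution of the Hodge
locus, Invent. Math. 235 (2024).
\item[{[BD]}] F. Barroero, G. Dill: Distinguished categories and the Zilber--Pink
conjecture, Amer. J. Math. 147 (2025).
\item[{[Bo]}] S. Boucksom: On the volume of a line bundle, Internat. J. Math. 13
(2002).
\item[{[BOPY]}] J. Bryan, G. Oberdieck, R. Pandharipande, Q. Yin: Curve counting on
abelian surfaces and threefolds, Algebr. Geom. 5 (2018).
\item[{[DR]}] C. Daw, J. Ren: Applications of the hyperbolic Ax--Schanuel conjecture,
Compositio Math. 154 (2018).
\item[{[De]}] P. Deligne: Vari\'et\'es de Shimura, Proc. Sympos. Pure Math. 33,
Part 2 (1979).
\item[{[DGH]}] V. Dimitrov, Z. Gao, P. Habegger: Uniformity in Mordell--Lang for
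curves, Ann. of Math. 194 (2021).
\item[{[FC]}] G. Faltings, C.-L. Chai: Degeneration of Abelian Varieties, Springer,
1990.
\item[{[G]}] P. Griffiths: Periods of integrals on algebraic manifolds III, Publ.
Math. IH\'ES 38 (1970).
\item[{[HP]}] P. Habegger, J. Pila: O-minimality and certain atypical intersections,
Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\item[{[LS]}] H. Lange, E. Sernesi: Curves of genus $g$ on an abelian variety of
dimension $g$, arXiv:math/0206247.
\item[{[MW]}] D. Masser, G. W\"ustholz: Endomorphism estimates for abelian varieties,
Math. Z. 215 (1994).
\item[{[MZ]}] D. Masser, U. Zannier: Abelian varieties isogenous to no Jacobian, Ann.
of Math. 191 (2020).
\item[{[MPT]}] N. Mok, J. Pila, J. Tsimerman: Ax--Schanuel for Shimura varieties,
Ann. of Math. 189 (2019).
\item[{[Mo]}] B. Moonen: Linearity properties of Shimura varieties I, J. Algebraic
Geom. 7 (1998).
\item[{[OA]}] OpenAI: The $E\times$CM component of Zilber--Pink for curves in
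$\cA_2$, preprint (2026), github.com/openai/math.
\item[{[Or]}] M. Orr: Families of abelian varieties with many isogenous fibres,
J. Reine Angew. Math. 705 (2015).
\item[{[PS]}] Y. Peterzil, S. Starchenko: Definability of restricted theta functions
and families of abelian varieties, Duke Math. J. 162 (2013).
\item[{[P1]}] G. P. Pirola: Curves on generic Kummer varieties, Duke Math. J. 59
(1989).
\item[{[P2]}] G. P. Pirola: Abel--Jacobi invariant and curves on generic abelian
varieties, in: Abelian Varieties (Egloffstein, 1993), de Gruyter, 1995.
\item[{[Ri]}] K. Ribet: Hodge classes on certain types of abelian varieties, Amer. J.
Math. 105 (1983).
\item[{[R]}] R. Richard: Pink and mixed Hybrid Conjecture for $\cA_g$,
arXiv:2612.15064.
\item[{[RY]}] R. Richard, A. Yafaev: Generalised Andr\'e--Pink--Zannier conjecture
for Shimura varieties of abelian type, Publ. Math. IH\'ES 141 (2025).
\item[{[T]}] J. Tsimerman: Abelian varieties are not quotients of low-dimension
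Jacobians, arXiv:2302.05860.
\item[{[X]}] G. Xiao: Fibered algebraic surfaces with low slope, Math. Ann. 276
(1987).
\end{itemize}
\end{document}
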